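# On the global existence and sharp decay of a hypersonic shock wave attached to a three-dimensional pointed body

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a global smooth attached shock for 3-D steady potential flow past an infinite pointed body at large Mach number. The body needs no symmetry and need not be close to a cone, and the perturbation of the incoming flow need not be small. Near the vertex and near infinity the body coincides with convex cones, in general non-circular, on which the cross-flow is subsonic. In between it is arbitrary, as long as the hypersonic limit flow on it is supersonic. Downstream, the solution tends to a self-similar one. If the far cone is circular, the rate of convergence is $z^{-2}$. This rate is optimal, and the leading term is determined by the mass flux of the incoming perturbation.

## §1. Introduction

This paper deals with the shock that a steady supersonic stream forms at the vertex of an infinitely long body. For a circular cone, the classical solution is the self-similar conic shock [6]. Li, Witt, and Yin [11] proved that it is globally stable under perturbations without symmetry. Their theorem requires a slender cone, a large Mach number, and a perturbation that is small compared with a negative power of that number. It gives the decay rate $z^{-m_0}$, $m_0<\frac12$. We show that, at large Mach numbers, the slenderness and the smallness can both be dropped, and we find the true rate.

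Let $x=(x',z)\in\mathbb R^2\times\mathbb R$ and $\gamma>1$. Choose units in which the unperturbed stream has velocity $e_3$ and the sound speed satisfies $c^2=\rho^{\gamma-1}$. If $M$ is the Mach number of this stream, its sound speed and density are
$$\kappa=1/M,\qquad \delta=\kappa^{2/(\gamma-1)}.$$
The potentials $\Phi^-$ ahead of the shock $\Gamma$ and $\Phi^+$ behind it solve
$$\operatorname{div}(\rho\nabla\Phi)=0,\qquad \rho^{\gamma-1}=\kappa^2+\tfrac{\gamma-1}2(1-|\nabla\Phi|^2).\tag{1.1}$$
The body is $\{z\ge Z(x')\}$, where $Z\in C^\infty(\mathbb R^2\setminus\{0\})$ is positive and agrees with positive functions homogeneous of degree one near $0$ and near $\infty$. Thus its surface $\Sigma$ coincides with a cone $\Sigma_-$ near the vertex and with a cone $\Sigma_+$ near infinity. Let $\mathbf n$ be the outer normal of the body and $\mathbf n_\Gamma$ the normal of $\Gamma$. The boundary conditions are
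$$\partial_{\mathbf n}\Phi^+=0\ \text{ on }\Sigma;\qquad [\Phi]=0,\quad[\rho\nabla\Phi]\cdot\mathbf n_\Gamma=0,\quad\rho^+>\rho^-\ \text{ on }\Gamma.\tag{1.2}$$
On $z=0$ we prescribe
$$\Phi^-=\kappa\Phi_0,\qquad\partial_z\Phi^-=1+\kappa^2\Phi_1,\tag{1.3}$$
where $\Phi_0,\Phi_1\in C_0^\infty(\mathbb R^2\setminus\{0\})$ satisfy only the no-vacuum condition $(\gamma-1)(\Phi_1+\frac12|\nabla\Phi_0|^2)<1$. The incoming density may therefore differ from $\delta$ by any fixed factor.

Define the inclination $\alpha$ of $\Sigma$ by $\sin\alpha=-e_3\cdot\mathbf n$, and set
$$u^0=e_3+\mathbf n\sin\alpha,\qquad c^0=\sqrt{(\gamma-1)/2}\,\sin\alpha .$$
These will be the limits of the velocity and of the sound speed behind the shock as $M\to\infty$. We assume:

- **(H1)** The limit flow is supersonic: $|u^0|>c^0$ on $\Sigma$, that is, $|\nabla Z|^2>\frac{\gamma-1}2$.
- **(H2)** On $\Sigma_\pm$ the cross-flow is subsonic: $|u^0\times x|<c^0|x|$.
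- **(H3)** Along each generator of $\Sigma_\pm$ on which $u^0\times x=0$, the cone is convex with non-zero curvature.

**Theorem 1.1.** *Under (H1)–(H3) there is $M_*$ such that, for $M\ge M_*$, problem (1.1)–(1.3) has a global supersonic solution with a single shock, attached to the vertex. The solution and the shock are $C^\infty$ away from the vertex. The shock layer has thickness comparable to $\delta z$, and $\nabla\Phi^+=u^0+O(\kappa+\delta)$ uniformly in it.*

*The uniform stream past $\Sigma_+$ has a self-similar solution $(\hat\Phi,\hat\Gamma)$ with the same properties. For every $m_0<\frac12$, as $z\to\infty$, one has $\nabla\Phi^+-\nabla\hat\Phi=O(z^{-m_0})$, and $\Gamma$ lies within $O(z^{1-m_0})$ of $\hat\Gamma$.*

Here $\hat\Phi$ is extended smoothly and homogeneously across $\hat\Gamma$. Let $R=|x|$, let $\omega$ be the angle between $x$ and $e_3$, and let
$$\mathfrak m=\int_{z=0}(\rho^-\partial_z\Phi^--\delta)\,dx'.$$

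**Theorem 1.2.** *Suppose in addition that $\Sigma_+=\{\omega=\alpha_+\}$ is circular. Let $u_R,u_\omega,c$ be the velocity components and the sound speed of $\hat\Phi$, and put*
$$\Theta(\omega)=\exp\Big(-\int_{\alpha_+}^\omega\frac{u_Ru_\omega}{c^2-u_\omega^2}\,d\omega\Big).$$
*For large $M$ there are $b^*>0$, given in (7.5), and $s_1>0$, both depending only on $\gamma,\alpha_+,M$, such that*
$$\Phi^+=\hat\Phi-\frac{\mathfrak m}{2\pi b^*}\,\frac{\Theta(\omega)}{R}+O(R^{-1-s_1}).\tag{1.4}$$
*The expansion can be differentiated. In particular, $\nabla\Phi^+-\nabla\hat\Phi$ and the angular deviation of the shock are $O(z^{-2})$, and this order is attained exactly when $\mathfrak m\ne0$.*

**Remark 1.1.** For the cone $|x'|=b_0z$, (H2) and (H3) hold automatically and (H1) reads $b_0^2<2/(\gamma-1)$. This is the whole range in which the hypersonic limit flow is supersonic. The threshold $M_*$ is uniform for bounded sets of data that stay away from vacuum. Hence the theorems contain [11, Theorem 1.1], with its rate $z^{-m_0}$ improved to $z^{-2}$.

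**Remark 1.2.** Between the two cones, only (H1) is required. The body may have large non-symmetric bumps and concave parts, and the leading term in (1.4) does not depend on them. The cones themselves may be far from axisymmetric. A circular cone of half-angle $\alpha_0$ at incidence $\alpha_1<\alpha_0$ is admissible if
$$\tan^2(\alpha_0+\alpha_1)<\tfrac2{\gamma-1},\qquad\sin^2\alpha_1<\tfrac{\gamma-1}2\sin^2(\alpha_0-\alpha_1).$$
For air, $\alpha_0=40^\circ$ and $\alpha_1=10^\circ$ is an example.

**Remark 1.3.** We do not know whether (H2) and (H3) can be removed. The first makes the self-similar problem elliptic, and the second keeps the slope of the rescaled layer bounded. We do not claim that the rate in Theorem 1.1 is optimal for non-circular $\Sigma_+$.

We turn to earlier work. Axisymmetric perturbations of a circular cone were treated for smooth solutions in [5], [7], [10], and in BV in [3], [13], [18]. Without symmetry, there are the local result [4] for nearly circular tips, the global result [19] with a Dirichlet condition on the body, and [11]. For plane flow, Hu and Qu [9] constructed hypersonic shocks on wedges that are not close to straight ones. Theorem 1.1 can be viewed as a three-dimensional counterpart of their result.

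The proof starts from the classical thin-layer picture of hypersonic flow [8]. We fix the layer by a partial hodograph transformation of the kind used in [12]. Its thickness solves a transport equation to leading order. On a non-circular cone this equation loses regularity where streamlines converge, so we keep a viscous term of size $\delta$ and expand in powers of $\sqrt\delta$.

The main step is an energy estimate that is uniform in $\delta$. The shock dissipates derivatives along the flow, while the scale invariance acts along the generators, and with cross-flow these directions differ. We reconcile them by estimating the two characteristic derivatives of the solution with suitable weights, together with a multiplier of Morawetz type. A Nash–Moser iteration in the style of [16] then corrects the approximate solution. Using high-order approximations to offset powers of a small parameter is an idea found, for instance, in [17].

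In §2 we construct the approximate solution, and in §3 we linearize. The energy estimates occupy §4 and §5. The two theorems are proved in §6 and §7, and the appendix contains a lemma on an ordinary differential equation.

We use the following conventions:

- $\varepsilon=\sqrt\delta$, and $\delta$ is small.
- $C$, $c_0>0$, and the constants in $O(\cdot)$ are independent of $\delta$, except in decay statements for a fixed $M$.
- $K$ denotes a constant $C\delta^{-n}$, where $n$ depends only on the number of derivatives involved.

## §2. Analysis of the thin shock layer

**Lemma 2.1.** *Outside the body, (1.1) and (1.3) have a smooth solution $\Phi^-$ that equals $z$ near the vertex and for $z\ge z_1$, with $z_1$ independent of $M$. The functions $(\Phi^--z)/\kappa$ and $\log(\rho^-/\delta)$ and all their derivatives are bounded uniformly in $M$.*

**Proof.** Put $\Phi^-=z+\kappa\varphi(t,x')$ with $t=\kappa z$, and $\rho^-=\delta\varrho$. Then
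$$\partial_t\big(\varrho(1+\kappa^2\varphi_t)\big)+\operatorname{div}_{x'}(\varrho\nabla_{x'}\varphi)=0,\qquad\varrho^{\gamma-1}=1-(\gamma-1)\big(\varphi_t+\tfrac12|\nabla_{x'}\varphi|^2+\tfrac{\kappa^2}2\varphi_t^2\big).$$
This equation is strictly hyperbolic in $t$, uniformly as $\kappa\to0$. By local existence theory [15], it has a uniformly smooth solution on a fixed interval $0\le t\le t_0$, and the support moves with bounded speed. For a large fixed $z_1$ and small $\kappa$, the support at $z=z_1$ lies inside the body. Continue $\Phi^-$ by $z$ from there on. ∎

By (H1), $Z$ has no critical points. So $\Sigma\setminus\{0\}$ has coordinates $(\tau,\theta)\in\mathbb R\times\mathbb T$, where $e^\tau=\Phi^-|_\Sigma$ and $\theta$ is the polar angle near both ends. Extend them as constants along the normals, and define $y$ by $\Phi^-=e^\tau(1-y)$.

Call a function *regular* if it and all its derivatives are bounded uniformly in $\delta$, and it is independent of $\tau$ on each of the *ends* $\pm\tau\ge\tau_0$. Here $\tau_0$ is a large fixed number. In the coordinates $(\tau,\theta,y)$ the Euclidean metric is $e^{2\tau}g$, where $g$ is regular and $g^{13}=g^{23}=0$ at $y=0$.

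Write $\Phi^+=e^\tau(1-V)$ and
$$P=(1-V-V_\tau,-V_\theta,-V_y),\qquad J^i=\sqrt g\,\rho\,g^{ij}P_j,\qquad|\nabla\Phi^+|^2=g^{ij}P_iP_j.$$
The corresponding flux of $\Phi^-$ is $\delta j$, with $j$ regular. The shock is $\{V=y\}$. We introduce an unknown $v(\tau,\theta,\eta)$, $0\le\eta\le1$, by
$$y=\delta\eta v,\qquad V=\delta v.$$
With $\mathcal J=v+\eta v_\eta$ and $a\in\{\tau,\theta\}$,
$$\partial_y=\frac{\partial_\eta}{\delta\mathcal J},\qquad\partial_a|_y=\partial_a-\frac{\eta v_a}{\mathcal J}\partial_\eta,\qquad V_y=\frac{v_\eta}{\mathcal J},\qquad V_a=\frac{\delta vv_a}{\mathcal J}.\tag{2.1}$$
The shock becomes the face $\eta=1$, again denoted by $\Gamma$. The problem is now to solve
$$\begin{aligned}E(v)&:=2J^1+\partial_\tau|_yJ^1+\partial_\theta|_yJ^2+\partial_yJ^3=0,\\ S(v)&:=\delta^{-1}(J-\delta j)\cdot(-\delta v_\tau,-\delta v_\theta,1)=0\ \text{ on }\Gamma,\qquad v_\eta=0\ \text{ on }\eta=0.\end{aligned}\tag{2.2}$$

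The following regular functions are evaluated at $y=0$, $P=(1,0,0)$:
$$\beta=\frac{g^{12}}{g^{11}},\quad\mathfrak a=\sqrt g\rho g^{11},\quad\mathfrak k=\sqrt g\rho(g^{22}-\beta g^{12}),\quad\mathfrak l=\sqrt g\rho g^{33},\quad\mathfrak p=\mathfrak a\Big(\frac{g^{11}}{c^2}-1\Big),$$
$$\mathfrak e=\sqrt g\rho\,\partial_yg^{13},\qquad\mathfrak f=-j^3,\qquad\nu=\sqrt{\mathfrak k/\mathfrak p}.$$
Set $T=\partial_\tau+\beta\partial_\theta$, the direction of the flow, and $\mathfrak d=\mathfrak a(2+\beta_\theta+T\log\mathfrak a)$.

**Lemma 2.2.** *One has $\mathfrak a,\mathfrak k,\mathfrak l,\mathfrak p,\mathfrak f\ge c_0$, and $|\beta|\le\nu-c_0$ on the ends. There are $\sigma\in(0,\frac14]$ and a regular function $\Xi\ge c_0$ such that*
$$1+T\log\Xi\ge4\sigma,\qquad1+\beta_\theta+T\log\Xi\ge4\sigma.\tag{2.3}$$

**Proof.** The lower bounds follow from (H1), since $g^{11}=|u^0|^2+O(\kappa)$ and $c=c^0+O(\kappa)$. Next,
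$$\mathfrak p(\nu^2-\beta^2)=\sqrt g\rho\big(g^{22}-(g^{12})^2/c^2\big).$$
On the ends, $(g^{12})^2/g^{22}$ is the squared cross-flow speed, so (H2) gives the bound for $\beta$.

On $\Sigma_\pm$ write $z=Rf(s)$, where $s$ is arc length on the unit sphere. Then $Ts=ff'/(f^2+f'^2)$, so $Tf>0$ unless $f'=0$. Where $f'=0$, one has $1+\beta_\theta=(f+f'')/f$. This equals $\sin\alpha/f$ times the geodesic curvature of the spherical cross-section, which is positive by (H3). Hence $\log\Xi=\Lambda f$ works on the two cones if $\Lambda$ is large. Interpolate between them, and add a non-decreasing function of $\tau$ that is constant on the ends and increases fast in the region of interpolation. ∎

We look for $v=h(\tau,\theta)+\delta w(\tau,\theta,\eta)$ with $w|_{\eta=1}=w_\eta|_{\eta=0}=0$. By (2.1),
$$J^1=\mathfrak a+O(\delta),\qquad J^3=\delta(\mathfrak e\eta h-\mathfrak lw_\eta/h)+O(\delta^2),$$
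and $J^2-\beta J^1=-\delta\mathfrak kh_\theta+\delta\eta h\cdot(\text{regular})+O(\delta^2)$. The remainders are smooth functions of $h,w$ and their first derivatives. Therefore
$$E=E_0-\delta\mathfrak kh_{\theta\theta}+\delta E_1,\qquad S=S_0+\delta S_1,\tag{2.4}$$
$$E_0=\mathfrak d+\mathfrak e-\mathfrak lw_{\eta\eta}/h^2,\qquad S_0=\mathfrak eh-\mathfrak lw_\eta/h+\mathfrak f-\mathfrak aTh.$$
Here $E_1,S_1$ are smooth functions, with regular coefficients, of $(h,w,h_\theta,w_\theta)$ and of their derivatives of order at most two along $T,\varepsilon\partial_\theta,\partial_\eta$. Note that
$$h\int_0^1E_0\,d\eta-S_0=\mathfrak aTh+\mathfrak dh-\mathfrak f.\tag{2.5}$$

Fix cut-offs $\chi_\pm(\tau)$, supported in the ends and equal to $1$ near $\pm\infty$. Let $\mathcal A$ be the class of $\delta$-dependent functions
$$f=\chi_-f_-+\chi_+f_++f_0,\tag{2.6}$$
with $f_\pm$ independent of $\tau$, that have the following property. All derivatives of $f_\pm$ and of $e^{2\sigma|\tau|}f_0$ along $T,\varepsilon\partial_\theta,\partial_\eta$ are bounded uniformly in $\delta$, where $|\tau|$ is smoothed near $0$. This class is closed under smooth compositions.

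**Lemma 2.3.** *Let $a\in\mathcal A$, $a\ge c_0$, $i\in\{0,1\}$, and*
$$\mathcal P_i=T+\mathfrak d/\mathfrak a+i\beta_\theta-\delta a\,\partial_\theta^2.$$
*For $f\in\mathcal A$, the equation $\mathcal P_ih=f$ on $\mathbb R\times\mathbb T$ has a unique bounded solution, and $h\in\mathcal A$. If $f\ge c_0$, then $h$ has a uniform positive lower bound.*

**Proof.** By (2.3), $\mathcal P_i(\Xi^2/\mathfrak a)\ge7\sigma\,\Xi^2/\mathfrak a$. The maximum principle gives existence, uniqueness, the upper bound, and the lower bound. The same argument gives solutions $h_\pm$ of the limit equations, and these are independent of $\tau$ by uniqueness. The barrier $\Xi^2/(\mathfrak a\cosh2\sigma\tau)$ then bounds $h-\chi_-h_--\chi_+h_+$.

On a unit $\tau$-interval, straighten $T$ and divide the angular variable by $\varepsilon$. The operator becomes uniformly parabolic with uniformly smooth coefficients. Interior Schauder estimates give the bounds for the derivatives. ∎

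**Lemma 2.4.** *For every $N$ there is $\bar v=h+\delta w$ with $h\ge c_0$, $h,w,h_\theta,w_\theta\in\mathcal A$, $\bar v_\eta|_{\eta=0}=0$, and $E(\bar v),S(\bar v)\in\varepsilon^N\mathcal A$.*

**Proof.** Let $\mathcal P_0h_0=\mathfrak f/\mathfrak a$, with $a=1$. Then $\partial_\theta h_0$ is a bounded solution of an equation $\mathcal P_1(\cdot)\in\mathcal A$, so it belongs to $\mathcal A$. Define $w_0$ by $E_0(h_0,w_0)=0$. By (2.4) and (2.5), the residual lies in $\varepsilon\mathcal A$.

Suppose that $(h,w)-(h_0,w_0)\in\varepsilon\mathcal A$ and that the residual is $-\varepsilon^n(f_1,f_2)$, with $f_1,f_2\in\mathcal A$ and $n\ge1$. Add $\varepsilon^n(\dot h,\dot w)$, with $\dot h,\dot w\in\mathcal A$. Then $(h,w,h_\theta,w_\theta)$ changes by an element of $\varepsilon^{n-1}\mathcal A$, so $\delta E_1$ and $\delta S_1$ change by elements of $\varepsilon^{n+1}\mathcal A$. The new residual thus lies in $\varepsilon^{n+1}\mathcal A$ provided that
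$$\dot E_0-\delta\mathfrak k\dot h_{\theta\theta}=f_1,\qquad\dot S_0=f_2,$$
where dots denote derivatives at $(h_0,w_0)$. By (2.5), the second equation can be replaced by
$$\mathfrak aT\dot h+\mathfrak d\dot h-\delta h_0\mathfrak k\dot h_{\theta\theta}=h_0\int_0^1f_1\,d\eta-f_2.$$
Lemma 2.3 gives $\dot h$. The first equation then gives $\dot w$ by two integrations in $\eta$. ∎

## §3. Linearization of the nonlinear problem

Let $X_k$ be the space of functions (2.6), on the whole domain or on $\Gamma$, with the norm
$$\langle f\rangle_k=\|f_-\|_{H^k}+\|f_+\|_{H^k}+\|\cosh(\sigma\tau)f_0\|_{H^k}.$$
The usual Sobolev, trace, and Moser inequalities hold in this scale. Fix a sufficiently large integer $d$, take $N$ large, and consider
$$v=\bar v+\zeta,\qquad\zeta\in X_\infty,\quad\zeta_\eta|_{\eta=0}=0,\quad\langle\zeta\rangle_d\le\delta^d.\tag{3.1}$$
Put $h=v|_\Gamma$ and
$$\partial=(\partial_\tau,\partial_\theta),\qquad D=(\partial_\tau,\partial_\theta,\delta^{-1}\partial_\eta),\qquad L_\pm=T\pm\nu\partial_\theta.$$
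For a variation $\dot v$ we use the good unknown of Alinhac [2], here $\phi=e^\tau v\dot v/\mathcal J$.

**Lemma 3.1.** *The wall condition becomes $\phi_\eta=0$, and*
$$\delta^{-1}e^\tau\mathcal J\dot E=\mathcal L\phi:=-e^{-\tau}D_i(e^\tau A^{ij}D_j\phi)+A^0\phi,$$
$$-e^\tau\dot S=\mathcal B\phi:=\partial_N\phi+B^a\partial_a\phi+B^0\phi,\qquad\partial_N:=A^{3j}D_j.$$
*The matrix $A=A_0+\delta A_1$ is symmetric, $A^{13}=A^{23}=0$ at $\eta=0$, and*
$$A_0(D\psi,D\psi)=-pL_+\psi L_-\psi+q(D_3\psi)^2,\qquad p=h\mathfrak p,\quad q=\mathfrak l/h,$$
$$B^a\partial_a=\mathfrak aT+\delta B_1^a\partial_a,\qquad B^0=\mathfrak d-\mathfrak a+O(\varepsilon).$$
*Moreover,*
$$\begin{gathered}A_1,\ TA_1,\ B_1^a,\ DA,\ \partial B^0,\ A^0,\ \partial A^0=O(1),\qquad\partial A_1,\ \partial B_1^a,\ \partial DA=O(\varepsilon^{-1}),\\ \partial_\tau A=O(e^{-\sigma|\tau|}).\end{gathered}\tag{3.2}$$

**Proof.** At a fixed point of space, the variation of $\Phi^+$ is $-\delta\phi$. Hence $\dot J^i=-\delta e^{-\tau}a^{ij}\partial_j\phi$, where
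$$a^{ij}=\sqrt g\rho\big(g^{ij}-P^iP^j/c^2\big),\qquad P^i=g^{ij}P_j.$$
Transforming this tensor density by (2.1) gives $A$. The displacement $\dot y=\delta\eta\dot v$ contributes $A^0=\mathcal J\eta E_\eta/(\delta v)$. At the wall, $g^{13}=g^{23}=P^3=0$, so $A^{13}=A^{23}=0$ there.

Let $[J]=J-\delta j$, and let $d_a$ be differentiation along the shock. Since $\Phi^-$ solves (1.1),
$$\partial_y[J]\cdot(-\delta h_\tau,-\delta h_\theta,1)=E-2[J^1]-d_a[J^a].$$
It follows that
$$\dot S=-e^{-\tau}\partial_N\phi-e^{-2\tau}d_a(e^{2\tau}[J^a]\dot h)+E\dot h.$$
This gives $B^a=[J^a]\mathcal J/v$ and $B^0=B^1+\partial_aB^a-\mathcal JE/v$.

For $\zeta=0$, the functions $p,q,p_\theta,q_\theta,A_1,B_1^a$ belong to $\mathcal A$ by Lemma 2.4, and $E\in\varepsilon^N\mathcal A$. This yields all the bounds. They persist under (3.1). ∎

We therefore study the problem
$$\mathcal L\phi=F,\qquad\phi_\eta|_{\eta=0}=0,\qquad\mathcal B\phi=G\ \text{ on }\Gamma.\tag{3.3}$$
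Letting $\tau\to\pm\infty$ in the coefficients gives two *limit problems*, with coefficients independent of $\tau$.

## §4. A uniform energy estimate

At fixed $\tau$, let $\|\cdot\|$ be the norm of $L^2(\mathbb T\times[0,1])$ and $|\cdot|_\Gamma$ that of $L^2(\mathbb T\times\{1\})$. Primes denote $d/d\tau$. Put $\phi_3=D_3\phi$ and
$$\mathsf s=\delta^{-1}\big(|\phi|_\Gamma^2+|\partial\phi|_\Gamma^2\big),\qquad\mathsf e=\|D\partial\phi\|^2+\delta^{-1}\|\phi_3\|^2+\mathsf s,\qquad\mathsf r=\|F\|^2+|G|_\Gamma^2+|\partial G|_\Gamma^2.$$

**Theorem 4.1.** *There is a quadratic functional $\mathcal E$ with $c_0\mathsf e\le\mathcal E\le C\mathsf e$ such that smooth solutions of (3.3) satisfy*
$$\mathcal E'\le\big(1+C\mathbf 1_{|\tau|\le\tau_0}\big)\mathcal E+C\|\partial F\|\,\mathcal E^{1/2}+K\mathsf r.\tag{4.1}$$
*For the limit problems, the indicator term is absent and $\mathcal E$ does not depend explicitly on $\tau$.*

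**Proof.** Write $\mathsf{Err}$ for any bound of the form $C\varepsilon\mathsf e+C\|\partial F\|\mathsf e^{1/2}+K\mathsf r$. We use the following identity, valid for $X=X^kD_k$:
$$\begin{aligned}-D_i(A^{ij}D_j\psi)X\psi={}&D_i\big(\tfrac12X^iA(D\psi,D\psi)-A^{ij}D_j\psi\,X\psi\big)\\&+A^{ij}D_j\psi\,(D_iX^k)D_k\psi-\tfrac12D_k(X^kA^{ij})D_i\psi D_j\psi.\end{aligned}\tag{4.2}$$
It will be applied to $\phi$ and its tangential derivatives. These all satisfy $\psi_\eta=0$ at the wall, so no flux arises there.

**Step 1. Preliminary bounds.** Integration in $\eta$ gives
$$\|\psi\|\le|\psi|_\Gamma+\delta\|D_3\psi\|,\qquad\|\phi_3\|,\ |\phi_3|_\Gamma\le\delta\|D_3\phi_3\|.$$
Together with the equation, this yields
$$\|\phi\|^2+\|D\phi\|^2\le C\delta\mathsf e,\qquad\|D^2\phi\|^2\le C(\mathsf e+\mathsf r),\qquad\|qD_3\phi_3-pL_-L_+\phi\|^2\le C(\delta\mathsf e+\mathsf r).\tag{4.3}$$
The shock condition then gives $|T\phi|_\Gamma\le C(|\phi|_\Gamma+\delta\mathsf e^{1/2}+\mathsf r^{1/2})$.

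Let $\psi\in\{\phi,T\phi,\phi_\theta\}$. Put $i=1$ if $\psi=\phi_\theta$, and $i=0$ otherwise. Differentiating (3.3) and using (3.2), we get
$$\|\mathcal L\psi\|\le C(\mathsf e^{1/2}+\|F\|+\|\partial F\|)$$
and, on $\Gamma$,
$$\begin{gathered}\partial_N\psi=-\mathfrak aT\psi-(\mathfrak d-\mathfrak a+i\mathfrak a\beta_\theta)\psi+\mathcal R_\psi,\\ \delta^{-1}|\mathcal R_\psi|_\Gamma^2\le C\delta^{-1}|\phi|_\Gamma^2+C\delta\big(\mathsf e+|\partial^2\phi|_\Gamma^2\big)+K\mathsf r.\end{gathered}\tag{4.4}$$
For $\psi=\phi$, the term $C\delta^{-1}|\phi|_\Gamma^2$ is absent.

**Step 2. Control of $\partial\phi_3$ and of the traces.** For these three functions $\psi$, multiply $\mathcal L\psi$ by $\lambda(\eta\psi_\eta+\frac12\psi)$, where $\lambda=\mathfrak a\Xi^{-3}$. By (4.2), the interior terms equal
$$\lambda q(D_3\psi)^2+O\big(\delta|D\psi|^2+|\psi||D\psi|+\psi^2\big).$$
The flux through a slice $\tau=\text{const}$ is $O(\varepsilon\mathsf e)$, and the contribution of $\mathcal L\psi$ is bounded by $\mathsf{Err}$. The integrand on $\Gamma$ is
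$$\tfrac\lambda2A(D\psi,D\psi)-\lambda\,\partial_N\psi\,D_3\psi-\tfrac\lambda{2\delta}\psi\,\partial_N\psi.$$
Its first two terms are at least $c_0\psi_\theta^2-C(T\psi)^2-C(\partial_N\psi)^2$.

Put $I=\frac1{4\delta}\int_\Gamma\lambda\mathfrak a\psi^2d\theta$. By (4.4), the integral of the third term equals
$$I'-I+\frac1{4\delta}\int_\Gamma\lambda\mathfrak a\big(3+(2i+1)\beta_\theta+3T\log\Xi\big)\psi^2d\theta-\frac1{2\delta}\int_\Gamma\lambda\psi\mathcal R_\psi\,d\theta.$$
The factor in parentheses is at least $12\sigma$, by (2.3). Add the three resulting inequalities, giving the one for $\psi=\phi$ a large weight. With $\mathsf t=|T^2\phi|_\Gamma^2+|T\phi_\theta|_\Gamma^2$, we obtain a functional $\mathsf e_1\ge c_0\mathsf s-C\varepsilon\mathsf e$ such that
$$\mathsf e_1'-\mathsf e_1+c_0\big(\|\partial\phi_3\|^2+|\partial^2\phi|_\Gamma^2+\mathsf s\big)\le C\mathsf t+\mathsf{Err}.\tag{4.5}$$

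**Step 3. Control of $D_3\phi_3$.** We have
$$D_3\phi_3\,L_-L_+\phi=D_3(\phi_3L_-L_+\phi)-L_-(\phi_3L_+\phi_3)+L_-\phi_3L_+\phi_3.$$
Integrate this over a slice. Use (4.3) on the left and $\delta^{-1}|\phi_3|_\Gamma\le\|D_3\phi_3\|$ on $\Gamma$. Add the inequality $(\delta^{-1}\|\phi_3\|^2)'\le2\|D_3\phi_3\|\|\partial\phi_3\|$. For
$$\mathsf e_2=\delta^{-1}\|\phi_3\|^2+\int\phi_3L_+\phi_3=\delta^{-1}\|\phi_3\|^2+O(\varepsilon\mathsf e),$$
the result is
$$\mathsf e_2'-\mathsf e_2+c_0\|D_3\phi_3\|^2\le C\big(\|\partial\phi_3\|^2+|\partial^2\phi|_\Gamma^2\big)+\mathsf{Err}.\tag{4.6}$$

**Step 4. Control of the characteristic derivatives.** Put
$$\mathsf g=\|D\phi_3\|^2+|\partial^2\phi|_\Gamma^2+\mathsf s,\qquad\psi=L_+\phi,\qquad u=L_+\psi,$$
and define $\iota$ by $[L_+,L_-]=\iota(L_+-L_-)$. By (3.2) and (4.3),
$$\|L_-\psi\|^2+\|\mathcal L\psi-L_+F+p\iota u\|^2\le C(\mathsf g+\delta\mathsf e+\mathsf r).\tag{4.7}$$
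Indeed, $[\mathcal L,L_+]\phi+p\iota u$ consists of bounded multiples of $L_-\psi$, $D_3\phi_3$, $\varepsilon D^2\phi$, $\varepsilon^{-1}D\phi$, and $\phi$. Also $\delta^{-1}\|D\phi\|^2\le C\mathsf g$.

The part of $\mathcal L\psi$ that comes from $-pL_+\psi L_-\psi$ equals
$$pL_-u+\tfrac12\big(p+\operatorname{div}(pL_-)+p\iota\big)u+O(|L_-\psi|),$$
where the divergence is taken in $(\tau,\theta)$. Multiply $\mathcal L\psi+p\iota u$ by $\varpi T\psi=\frac\varpi2(u+L_-\psi)$, with $\varpi\ge c_0$ regular. Treat the parts containing $q$ and $\delta A_1$ by (4.2). This produces the energy
$$\int\varpi\Big(\frac p4u^2+\frac p4(L_-\psi)^2+\frac q2(D_3\psi)^2\Big)+O(\delta\mathsf e)$$
and the interior term
$$\int\frac{p\varpi}4\big(1+3\iota-L_-\log\varpi\big)u^2.\tag{4.8}$$
By (4.7), all other interior terms are bounded by $C\mathsf e^{1/2}(\mathsf g+\mathsf r)^{1/2}+\mathsf{Err}$.

On the ends,
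$$\iota=\nu\,\partial_\theta(\beta/\nu)=L_-\log(1-\beta/\nu).$$
By Lemma 2.2 we may take $\varpi=(1-\beta/\nu)^3$ there, and then the factor in parentheses in (4.8) equals $1$.

By (4.4), the term on the shock satisfies
$$-\delta^{-1}\int_\Gamma\varpi\,\partial_N\psi\,T\psi\,d\theta\ge c_0\delta^{-1}|T\psi|_\Gamma^2-C\mathsf g-\mathsf{Err}.$$
Repeat the argument with $\nu$ replaced by $-\nu$, and let $\mathsf e_3$ be the sum of the two energies. Then $\mathsf e_3\ge c_0\|D\partial\phi\|^2-C\delta\mathsf e$. Since $\mathsf e\le C(\|L_+^2\phi\|^2+\|L_-^2\phi\|^2+\mathsf g+\mathsf r)$, we obtain
$$\mathsf e_3'+c_0(\mathsf e+\delta^{-1}\mathsf t)\le C\mathsf g+C\mathbf 1_{|\tau|\le\tau_0}\mathsf e+\mathsf{Err}.\tag{4.9}$$

**Step 5. Conclusion.** Take $\mathcal E=\Lambda_1\mathsf e_1+\Lambda_2\mathsf e_2+\mathsf e_3$, with constants $\Lambda_1\gg\Lambda_2\gg1$ independent of $\delta$. Then (4.5) and (4.6) absorb the term $C\mathsf g$ in (4.9). For small $\delta$, (4.9) in turn absorbs $C\Lambda_1\mathsf t$ and all multiples of $\varepsilon\mathsf e$, and $\mathcal E$ is equivalent to $\mathsf e$. This proves (4.1). For a limit problem, use throughout the weights of the corresponding end. ∎

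## §5. Higher-order weighted estimates

**Theorem 5.1.** *Assume (3.1), and let $f=e^{-\tau}(F,G)\in X_\infty$. Then (3.3) has a solution with $e^{-\tau}\phi\in X_\infty$, and for all $k$,*
$$\langle e^{-\tau}\phi\rangle_k\le K\big(\langle f\rangle_{k+4}+(1+\langle\zeta\rangle_{k+d})\langle f\rangle_4\big).\tag{5.1}$$
*The required smallness of $\delta$ does not depend on $k$.*

**Proof.** Let $\|\cdot\|_k$ be the $H^k$ norm with weight $e^{-\tau}\cosh\sigma\tau$. Let $\mathsf l_k(\tau)$ denote $K$ times a sum of slice norms of the following lower-order terms:

- derivatives of $F$ and $G$ of order at most $k+1$;
- products of a derivative of order $i$ of a coefficient and a derivative of order $j\le k+1$ of $\phi$, where $i+j\le k+3$.

By interpolation, the weighted $L^2$ norm of $\mathsf l_k$ is at most
$$K\big(\|(F,G)\|_{k+1}+\|\phi\|_{k+1}+(1+\langle\zeta\rangle_{k+d})\|\phi\|_0\big).\tag{5.2}$$

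**Step 1. An elliptic estimate.** Let $T_0=\partial_\tau+\beta_0\partial_\theta$, where $\beta_0$ is $\beta$ times a cut-off in $\tau$ equal to $1$ on $[-\tau_0,\tau_0]$. Then $|\beta-\beta_0|\le\nu-c_0$ everywhere.

Move all terms of (3.3) that contain $T_0$ to the right-hand side. What remains on a slice is a uniformly elliptic operator in $(\partial_\theta,D_3)$, with a Neumann condition and a uniformly oblique condition. In the variables $(\theta/\delta,\eta)$ the slice is a strip of unit width, and the coefficients are uniformly Lipschitz. The standard $H^2$ estimate [1] therefore gives, whenever $\psi_\eta|_{\eta=0}=0$,
$$\|D^2\psi\|\le C\|DT_0\psi\|+K\big(\|\mathcal L\psi\|+|\mathcal B\psi|_{H^{1/2}}+\|D\psi\|+\|\psi\|\big).$$
Apply this to $\psi=T_0^i\partial_\theta^{k-i}\phi$ for $i=k,k-1,\dots,0$. With $\mathcal E_k=\mathcal E[T_0^k\phi]$, we get
$$\|\partial^kD^2\phi\|\le C_k\mathcal E_k^{1/2}+\mathsf l_k.\tag{5.3}$$
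Solving the equation for $\phi_{\eta\eta}$ then bounds all derivatives of order $k+2$ by $K\mathcal E_k^{1/2}+\mathsf l_k$.

**Step 2. Commutation.** The function $T_0^k\phi$ solves (3.3) with data $F_k,G_k$. By (3.2) and the trace inequality,
$$\|F_k\|\le\mathsf l_k,\qquad\|\partial F_k\|\le C_ke^{-\sigma|\tau|}\|\partial^kD^2\phi\|+\mathsf l_k,$$
$$|G_k|_\Gamma^2+|\partial G_k|_\Gamma^2\le\mathsf l_k\|\partial^kD^2\phi\|+\mathsf l_k^2.$$
Theorem 4.1 and (5.3) yield
$$\mathcal E_k'\le\big(\tfrac54+C_ke^{-\sigma|\tau|}\big)\mathcal E_k+\mathsf l_k^2.$$
Multiply this by
$$\mathcal W=e^{-2\tau}\cosh^2(\sigma\tau)\exp\Big(-C_k\int_0^\tau e^{-\sigma|s|}ds\Big),$$
which satisfies $-\mathcal W'/\mathcal W\ge\frac32+C_ke^{-\sigma|\tau|}$.

If $\phi$ vanishes for very negative $\tau$, integration bounds $\|\phi\|_{k+2}$ by (5.2). For $k=0$, (4.1) and (4.3) give $\|\phi\|_2\le K\|(F,G)\|_1$ directly. By induction,
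$$\|\phi\|_{k+2}\le K\big(\|(F,G)\|_{k+1}+(1+\langle\zeta\rangle_{k+d})\|(F,G)\|_1\big).\tag{5.4}$$

**Step 3. Solvability for decaying data.** Let $F,G$ be smooth with compact support. On a bounded $\tau$-interval, change the angular variable so that $B^a\partial_a$ is a multiple of $\partial_\tau$. The weak form of (3.3) is then a second-order evolution equation in $H^1$. Its leading coefficient is positive, its spatial principal part is symmetric and coercive, its mixed principal part is skew-symmetric, and its boundary damping is positive.

Galerkin's method (see [14]) gives a solution that vanishes in the past, and the same energy estimate applies to its $\tau$-derivatives. Elliptic regularity makes the solution smooth. By (5.4) and density, the result extends to all data with finite norms $\|\cdot\|_k$.

**Step 4. The limits at $\pm\infty$.** For $\phi=e^\tau\varphi(\theta,\eta)$, each limit problem is an elliptic oblique derivative problem on an annulus, and hence has index zero. For such $\phi$ one has $\mathcal E_k=\mathcal E$ and $\mathcal E'=2\mathcal E$. So (4.1) gives uniqueness and an $H^2$ bound, and Step 1 gives the analogue of (5.4).

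Let $\phi_\pm$ be the resulting solutions for the data $e^\tau f_\pm$. Then $\phi-\chi_-\phi_--\chi_+\phi_+$ has to solve a problem with decaying data, which Step 3 covers. The product estimate in $X_k$ gives (5.1). ∎

## §6. Proof of Theorem 1.1

Set $\mathcal F(\zeta)=(E,S)(\bar v+\zeta)$ and $\langle f\rangle_k^*=\langle f\rangle_{k+4}$. On the set (3.1), Moser's inequalities give
$$\langle\mathcal F(\zeta)\rangle_k^*\le K(1+\langle\zeta\rangle_{k+d}).$$
They also bound $\mathcal F'$ and $\mathcal F''$ by $K$, as maps from $\langle\cdot\rangle_d$ to $\langle\cdot\rangle_0^*$. By Lemma 3.1 and Theorem 5.1, $\mathcal F'(\zeta)$ has a right inverse $\mathcal Q(\zeta)$ with
$$\langle\mathcal Q(\zeta)f\rangle_k\le K\big(\langle f\rangle_k^*+(1+\langle\zeta\rangle_{k+d})\langle f\rangle_0^*\big).$$
The powers of $\delta$ in these constants do not depend on $N$, whereas $\langle\mathcal F(0)\rangle_0^*\le C\varepsilon^{N-4}$.

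Apply the usual smoothing operators to $\zeta_\pm$ and $\cosh(\sigma\tau)\zeta_0$, and then the projection $\zeta\mapsto\zeta-\eta\,\zeta_\eta|_{\eta=0}$. This defines operators $\mathcal S_t$ that preserve the wall condition. With $r=d+2$, for $\zeta$ satisfying that condition,
$$\langle\mathcal S_t\zeta\rangle_{k+d}\le C_kt^r\langle\zeta\rangle_k,\qquad\langle(1-\mathcal S_t)\zeta\rangle_d\le C_kt^{r-k}\langle\zeta\rangle_k\quad(k\ge r).$$

Put $k_1=9r+10$ and $t_0=\delta^{-n_0}$. Here $n_0\ge d$ is chosen so large that $t_0$ dominates all the constants for $k\le k_1$ when $\delta$ is small. Then choose $N$ so that $\langle\mathcal F(0)\rangle_0^*\le t_0^{-4r-4}$. Define
$$t_{n+1}=t_n^{3/2},\qquad\zeta^0=0,\qquad\zeta^{n+1}=\zeta^n-\mathcal S_{t_n}\mathcal Q(\zeta^n)\mathcal F(\zeta^n).$$
Let $e_n=\langle\mathcal F(\zeta^n)\rangle_0^*$ and $b_n=1+\langle\zeta^n\rangle_{k_1+d}$. As long as (3.1) holds and $e_n\le1$,
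$$b_{n+1}\le t_n^{r+1}b_n,\qquad\langle\zeta^{n+1}-\zeta^n\rangle_d\le t_n^{r+1}e_n,\qquad e_{n+1}\le t_n^{2r+1}e_n^2+t_n^{r+1-k_1}b_n.$$
By induction, $b_n\le t_n^{2r+2}$, $e_n\le t_n^{-4r-4}$, and $\langle\zeta^{n+1}-\zeta^n\rangle_d\le t_n^{-2}$. In particular, (3.1) persists.

For any $k$, the first recursion holds with $k$ in place of $k_1$ once $n$ is large. Hence $\langle\zeta^{n+1}\rangle_k\le C_{k,\delta}t_n^{3r+3}$, with an exponent independent of $k$. By interpolation, $\zeta^n$ converges in every $X_k$ to a zero $\zeta$ of $\mathcal F$.

The function $v=\bar v+\zeta$ solves (2.2), is comparable to $1$, and has $P=(1,0,0)+O(\delta)$. This gives the thickness of the layer and $\nabla\Phi^+=u^0+O(\kappa+\delta)$. By (H1), the flow is supersonic and $\rho^+\ge c_0>\rho^-$. Since $\mathfrak f>0$, the gas crosses the shock into the layer. The component $v_+$ of $v$ has been computed from the cone $\Sigma_+$ alone. It solves (2.2) for this cone and defines $(\hat\Phi,\hat\Gamma)$.

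It remains to improve the decay. Fix $\delta$ and suppose that
$$v-v_+=O(e^{-m_1\tau})\quad\text{with all derivatives, as }\tau\to\infty.\tag{6.1}$$
We know this for $m_1=\sigma$. Put $\phi=\chi_+e^\tau v_+(v-v_+)/\mathcal J_+$, where $\mathcal J_+=v_++\eta\,\partial_\eta v_+$. By Taylor's formula, $\phi$ solves the limit problem at $v_+$, with data that are $O(e^{(1-2m_1)\tau})$ together with all derivatives. This problem commutes with $\partial_\tau$. Applying (4.1) to $\partial_\tau^k\phi$, and then Step 1 of §5, gives (6.1) with any exponent less than $\min(2m_1,\frac12)$. Finitely many repetitions reach any $m_0<\frac12$. ∎

## §7. Proof of Theorem 1.2

The construction of $v_+$ commutes with rotations, so $\hat\Phi$ is axisymmetric. At $\delta=0$, the self-similar axisymmetric equations $E_0=S_0=0$ have a unique, non-degenerate solution by (2.5). Hence $\hat\Phi$ is the thin-layer background solution of [11, §2]. Let $\hat\Gamma=\{\omega=\omega_s\}$, and let $u=\nabla\hat\Phi$.

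By Lemma 3.1, the linearized equation is $\operatorname{div}(\mathbf a\nabla\phi)=0$, where $\mathbf a=\rho(I-u\otimes u/c^2)$. Across $\hat\Gamma$, the tangential mass flux jumps by $(\rho-\delta)\cos\omega_s$, and the normal velocity jumps by
$$\sin\omega_s+u_\omega=(1-\delta/\rho)\sin\omega_s.\tag{7.1}$$
So the shock operator is a non-zero multiple of $(\mathbf a\nabla\phi)_\omega+\rho\cot\omega_s\,(\phi_R+\phi/R)$.

For $\phi=\phi_*\psi(\omega)$ with $\phi_*=(R/\Theta)^{\mu-1}e^{im\theta}$, one finds
$$\begin{aligned}(\mathbf a\nabla\phi)_\omega&=\frac{\rho\phi_*}R\Big(1-\frac{u_\omega^2}{c^2}\Big)\psi_\omega,\\(\mathbf a\nabla\phi)_R&=-\frac{\rho\phi_*}R\Big((\mu-1)\frac{|u|^2-c^2}{c^2-u_\omega^2}\psi+\frac{u_Ru_\omega}{c^2}\psi_\omega\Big).\end{aligned}\tag{7.2}$$
Introduce $\xi\in[0,\ell]$ by $d\omega=\rho\Theta\sin\omega\,(1-u_\omega^2/c^2)\,d\xi$, and let primes now denote $d/d\xi$. The transformed inhomogeneous problem is
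$$-\psi''+\big(m^2Q+(\mu^2-\mu)W\big)\psi=f_1,\qquad\psi'(0)=0,\qquad\psi'(\ell)+\mu b\psi(\ell)=f_2,\tag{7.3}$$
where
$$Q=\rho^2\Theta^2\Big(1-\frac{u_\omega^2}{c^2}\Big),\qquad W=\rho^2\Theta^2\sin^2\omega\Big(\frac{|u|^2}{c^2}-1\Big),\qquad b=(\rho\Theta\cos\omega)\big|_{\omega_s}.$$
In the layer, $\partial_\omega u_R=u_\omega=O(\delta)$ and $\partial_\omega u_\omega=O(1)$. Hence $|u|,c,\rho,\Theta$ have derivatives of size $O(\delta)$. Therefore $Q,W,b$ are comparable to $1$, and
$$\ell=O(\delta),\qquad Q'=O(\delta),\qquad W'/W=2b+O(\delta).\tag{7.4}$$
In particular,
$$b^*:=b-\int_0^\ell W\,d\xi>0.\tag{7.5}$$

Write $\mu=s+it$, $\mathsf W=\int_0^\ell W|\psi|^2d\xi$, and $\mathsf B=b|\psi(\ell)|^2$. The next lemma says that every wave loses enough energy at the shock, including those that graze it. It is proved in the appendix.

**Lemma 7.1.** *If $|s|\le3$, $m\in\mathbb Z$, and $f_1=0$, then every solution of (7.3) satisfies $1.05\,\mathsf W\le\mathsf B+C|f_2|^2$.*

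From now on $\delta$ is fixed.

**Lemma 7.2.** *There is $s_1\in(0,\frac1{100}]$ such that the solution operator of (7.3) is holomorphic for $-s_1\le s\le3$, except for a simple pole at $\mu=0$ when $m=0$. The residue takes values in the constant functions. Away from this pole, the operator is bounded polynomially in $(|\mu|,|m|)$.*

**Proof.** Let $f_1=0$ and $-\frac1{100}\le s\le3$. Multiplication by $\bar\psi$ gives
$$\int_0^\ell\big(|\psi'|^2+m^2Q|\psi|^2\big)d\xi+(\mu^2-\mu)\mathsf W+\mu\mathsf B=f_2\bar\psi(\ell).\tag{7.6}$$
The imaginary part reads
$$t\big(\mathsf B-(1-2s)\mathsf W\big)=\operatorname{Im}\big(f_2\bar\psi(\ell)\big).$$
Since $1-2s\le1.02$, Lemma 7.1 yields $\mathsf B+\mathsf W\le C(1+t^{-2})|f_2|^2$. So there are no non-real eigenvalues.

For real $\mu\ge0$, (7.6) and Lemma 7.1 leave only the eigenvalue $\mu=0$, with $m=0$ and $\psi$ constant. For $m=0$, the solution of the homogeneous equation with $\psi(0)=1$, $\psi'(0)=0$ satisfies
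$$\psi'(\ell)+\mu b\psi(\ell)=b^*\mu+O(\mu^2).$$
Hence the pole is simple.

For $|t|\le1$ and large $|m|$, the real part of (7.6) is uniformly coercive. The finitely many remaining values of $m$ have discrete sets of eigenvalues. This gives $s_1$, and also the bounds for $|t|\le1$.

Now let $|t|\ge\frac12$ and $s\ne\frac12$. Remove $f_1$ by solving the equation with Neumann conditions at both endpoints. That problem is self-adjoint, and its spectral parameter has imaginary part $t(2s-1)$. Together with the estimate for $f_1=0$, this gives a polynomial bound divided by $|2s-1|$.

To remove this factor near $\mu_0=\frac12+it_0$, $|t_0|\ge1$, multiply the operator by $1+16(\mu-\mu_0)^2$. On the circle $|\mu-\mu_0|=\frac14$ this function has modulus $4|2s-1|$. The maximum principle completes the proof. ∎

Take $\phi$ as at the end of §6, and assume (6.1). Apply the Laplace transform in $\tau$ and expand in a Fourier series in $\theta$. Since $\tau-\log(R/\Theta)$ depends only on $\eta$, this leads to (7.3). The transformed data are holomorphic for $s>2-2m_1$ and decrease rapidly in $(t,m)$.

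By Lemma 7.2 we may shift the contour of inversion. This gives (6.1) with any exponent less than $\min(2m_1,2)$, the higher $\eta$-derivatives being recovered from the equation. After finitely many steps, $m_1>\frac32$. We then shift to $s=-s_1$ and cross the pole.

At a fixed point of space, $\Phi^+-\hat\Phi$ differs from $-\delta\phi$ by $O(R^{1-2m_1})$. Hence, for some constant $\mathfrak c$,
$$\Phi^+-\hat\Phi=\mathfrak c\,\Theta/R+O(R^{-1-s_1}),$$
and likewise for the derivatives. By continuity of the potential, the shock is given by
$$\omega=\omega_s-\frac{\mathfrak c\,\Theta(\omega_s)}{\sin\omega_s+u_\omega(\omega_s)}R^{-2}+O(R^{-2-s_1}).\tag{7.7}$$

To find $\mathfrak c$, consider the mass flux through the part of a large half-sphere $\{|x|=R,\ z>0\}$ that lies outside the body. By conservation of mass, it equals $\delta\pi R^2+\mathfrak m$ for our solution and $\delta\pi R^2$ for the self-similar one.

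By (7.2) with $\mu=0$, the perturbation inside the layer contributes $2\pi\mathfrak c\int_0^\ell W\,d\xi+o(1)$ to the difference. By (7.1) and (7.7), the displacement of the shock contributes $-2\pi\mathfrak cb+o(1)$. Thus $\mathfrak m=-2\pi\mathfrak cb^*$, which proves (1.4). The statement on the exact order follows from (1.4) and (7.7). ∎

## Appendix

**Proof of Lemma 7.1.** Normalize $\psi(0)=1$, and set
$$U=|\psi|,\qquad\mathcal V=(t^2+s-s^2)W-m^2Q,\qquad\mathcal H=|\psi'|^2+\mathcal VU^2,\qquad\varsigma=t(2s-1).$$
The equation reads $\psi''+\mathcal V\psi=i\varsigma W\psi$. Hence $U''+\mathcal VU\ge0$ wherever $U>0$, and $\operatorname{Im}(\bar\psi\psi')=\varsigma\int_0^\xi WU^2$. It follows that
$$\mathcal H'=\mathcal V'U^2+2\varsigma^2W\int_0^\xi WU^2\ge\mathcal V'U^2.\tag{A.1}$$

We also use Sturm comparison in the following form. Suppose that $\mathcal V\le0$ on $(0,\xi_0)$ and $\mathcal V\le\Lambda^2$ on $(\xi_0,\xi_0+1/\Lambda)$. Then $U$ is non-decreasing on the first interval, and $U/\cos\Lambda(\xi-\xi_0)$ is non-decreasing on the second.

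*Case 1. These two intervals cover $(0,\ell)$ for some $\xi_0,\Lambda$.* Then $U\le2U(\ell)$, so $\mathsf W\le C\delta\mathsf B$. This case includes $\mathcal V\le0$, and also $|\mu|\le\delta^{-1/2}$ (take $\xi_0=0$).

In the other cases, $|\mu|>\delta^{-1/2}$ and $m^2\le C|\mu|^2$. Put $\Lambda^3=\max\mathcal V'$. By (7.4),
$$\mathcal V'=\Lambda^3(1+O(\delta))=2bW|\mu|^2(1+O(\delta)).$$

*Case 2. $\mathcal V(\ell)\ge\varepsilon|\mu|^2$.* Then $\mathcal V\ge\frac12\mathcal V(\ell)$ throughout. By (A.1) and the boundary condition,
$$U^2\le2\mathcal H(\ell)/\mathcal V(\ell)\le C\varepsilon^{-1}(\mathsf B+|f_2|^2).$$
Hence $\mathsf W\le C\varepsilon(\mathsf B+|f_2|^2)$.

*Case 3. $\mathcal V(\ell)<\varepsilon|\mu|^2$.* The boundary condition gives
$$\mathcal H(\ell)\le1.01\,b|\mu|^2\mathsf B+C|f_2|^2.\tag{A.2}$$
We claim that
$$-\mathcal V(0)\le\frac{\Lambda^3}{2.19}\int_0^\ell U^2d\xi.\tag{A.3}$$
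This is clear if $\mathcal V(0)\ge0$. Otherwise let $\mathcal V(\xi_0)=0$ and $r=\Lambda\xi_0$, so that $-\mathcal V(0)\le\Lambda^2r$. As we are not in Case 1, $\xi_0+1/\Lambda\le\ell$.

On $[0,\xi_0]$ one has $U\ge1$ and $U''\ge(1-C\delta)\Lambda^3(\xi_0-\xi)$. Hence
$$U(\xi_0)^2\ge(1-C\delta)\big(1+\tfrac23r^3\big)\ge(1-C\delta)\,3\cdot6^{-1/3}\,r.$$
Now $3\cdot6^{-1/3}>1.65$ and $\int_0^1\cos^2x\,dx>0.727$. By comparison,
$$\Lambda\int_0^\ell U^2d\xi\ge r+0.727\,U(\xi_0)^2\ge2.19\,r$$
for small $\delta$. This proves (A.3).

Finally, (A.1) and (A.3) give
$$\mathcal H(\ell)\ge0.54\,\Lambda^3\int_0^\ell U^2d\xi\ge1.07\,b|\mu|^2\mathsf W.$$
Together with (A.2), this proves the lemma. ∎

## References

[1] S. Agmon, A. Douglis, L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions I, Comm. Pure Appl. Math. 12 (1959).

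[2] S. Alinhac, Existence d'ondes de raréfaction pour des systèmes quasi-linéaires hyperboliques multidimensionnels, Comm. Partial Differential Equations 14 (1989).

[3] G.-Q. Chen, J. Kuang, Y. Zhang, Stability of conical shocks in the three-dimensional steady supersonic isothermal flows past Lipschitz perturbed cones, arXiv:2008.02409.

[4] S. Chen, Existence of stationary supersonic flows past a pointed body, Arch. Ration. Mech. Anal. 156 (2001).

[5] S. Chen, Z. Xin, H. Yin, Global shock waves for the supersonic flow past a perturbed cone, Comm. Math. Phys. 228 (2002).

[6] R. Courant, K. O. Friedrichs, *Supersonic Flow and Shock Waves*, Interscience, 1948.

[7] D. Cui, H. Yin, Global supersonic conic shock wave for the steady supersonic flow past a cone: polytropic gas, J. Differential Equations 246 (2009).

[8] W. D. Hayes, R. F. Probstein, *Hypersonic Flow Theory*, Academic Press, 1959.

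[9] D. Hu, A. Qu, Hypersonic flow onto a large curved wedge and the dissipation of shock wave, arXiv:2409.10059.

[10] D. Hu, Y. Zhang, Global conic shock wave for the steady supersonic flow past a curved cone, SIAM J. Math. Anal. 51 (2019).

[11] J. Li, I. Witt, H. Yin, On the global existence and stability of a three-dimensional supersonic conic shock wave, arXiv:1110.0626.

[12] J. Li, I. Witt, H. Yin, Global multidimensional shock waves for 2-D and 3-D unsteady potential flow equations, arXiv:1310.3470.

[13] W.-C. Lien, T.-P. Liu, Nonlinear stability of a self-similar 3-dimensional gas flow, Comm. Math. Phys. 204 (1999).

[14] J.-L. Lions, E. Magenes, *Non-Homogeneous Boundary Value Problems and Applications I*, Springer, 1972.

[15] A. Majda, *Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables*, Springer, 1984.

[16] X. Saint Raymond, A simple Nash–Moser implicit function theorem, Enseign. Math. 35 (1989).

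[17] B. Texier, K. Zumbrun, Nash–Moser iteration and singular perturbations, Ann. Inst. H. Poincaré Anal. Non Linéaire 28 (2011).

[18] Z. Wang, Y. Zhang, Steady supersonic flow past a curved cone, J. Differential Equations 247 (2009).

[19] Z. Xin, H. Yin, Global multidimensional shock wave for the steady supersonic flow past a three-dimensional curved cone, Anal. Appl. 4 (2006).
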